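\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Question}[Theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\bbz}{\mathbb Z}
\newcommand{\bbq}{\mathbb Q}
\newcommand{\bbc}{\mathbb C}
\newcommand{\bba}{\mathbb A}
\newcommand{\bbp}{\mathbb P}
\newcommand{\bbt}{\mathbb T}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Fbar}{\overline F}
\newcommand{\Fl}{F^{(\ell)}}
\newcommand{\cA}{\mathcal A_\ell}
\newcommand{\cV}{\mathcal V}
\newcommand{\cB}{\mathcal B}
\newcommand{\Hup}{\mathrm H}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
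\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Galois groups as symmetries of hyperplane arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be an infinite field and $\ell$ any prime invertible in $F$. Consider the complements of finitely many $F$-rational hyperplanes in projective spaces, and the linear maps between them. We prove that the automorphism group of their geometric pro-$\ell$ fundamental groupoids is the Galois group over $F$ of the maximal pro-$\ell$ extension of $F(\mu_\ell)$. For a subfield of $\bbc$ containing all roots of unity, this describes the Galois group of the maximal nilpotent extension by the topology of line arrangements, without reference to any algebraic extension.

We deduce a pro-$\ell$ analogue of Belyi's faithfulness theorem, and that the maximal pro-$\ell$ Galois group of a field containing $\mu_{\ell^\infty}$ is residually torsion-free nilpotent. The proof rests on Smith theory.
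\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent The question behind this paper is how much of the Galois theory of a field can be described by topology alone. Here are two theorems which express Galois groups in geometric terms.

\begin{Theorem}[Kucharczyk--Scholze, {\cite[Theorem 1.5]{KS}}]
Let $F$ be a field containing $\bbq(\zeta_\infty)$. There is a functorial compact Hausdorff space $X_F$ whose \'etale fundamental group is $\Gal(\Fbar/F)$.
\end{Theorem}

\begin{Theorem}[Pop, {\cite{Pop}}]
The absolute Galois group of $\bbq$ is the automorphism group of the functor which assigns to a $\bbq$-variety its geometric fundamental group, homomorphisms being taken up to conjugation.
\end{Theorem}

In both cases the algebraic closure is already present in the input. The space $X_F$ is made from the ring of rational Witt vectors, which is the ring of Galois invariants in $\bbz[\Fbar^\times]$. The category of varieties contains the affine line minus the roots of any polynomial. The same feature persists in the refinements of Pop's theorem by Topaz \cite{Topaz} and by Pop and Topaz \cite{PT}. The latter, which is the closest to our work, uses only hyperplane arrangements, but the individual hyperplanes are permuted by the Galois group.

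Kummer theory is a description of a different kind. If $F\supseteq\bbq(\zeta_\infty)$, it identifies $\Gal(F^{\mathrm{ab}}/F)$ with $\Hom(F^\times,\hat\bbz(1))$, a group of translation-invariant automorphisms of the fundamental groupoid of $\Gm$ on the base points $F^\times$. Only $F$ and the topology of the circle are involved. The conjecture that $\Gal(\overline\bbq/\bbq)$ equals the Grothendieck--Teichm\"uller group \cite{Drinfeld} would be another such description.

The group $\Gm$ does not see the addition of $F$. This also shows in \cite[Question 1.10]{KS}, which concerns the failure of the Steinberg relation on $X_F$. We bring in the addition in the most elementary way, by allowing all linear varieties next to $\Gm$.

\begin{Definition}
An \emph{arrangement complement} over $F$ is the complement in a projective space $\bbp(M)$ of a finite non-empty set of hyperplanes, each defined over $F$. A morphism between arrangement complements is \emph{linear} if it is induced by an $F$-linear map $M\to M'$.
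\end{Definition}

Fix a prime $\ell\neq\operatorname{char}F$. For an arrangement complement $U$ let $\Pi(U)$ be the pro-$\ell$ fundamental groupoid of $U_{\Fbar}$ on the set of base points $U(F)$.

\begin{Definition}
Let $\cA(F)$ be the group of families $\varphi=(\varphi_U)_U$, where $\varphi_U$ is a continuous automorphism of $\Pi(U)$ fixing every object, and the $\varphi_U$ commute with all linear morphisms.
\end{Definition}

The Galois action on paths is a homomorphism $\rho_F\colon\Gal(\Fbar/F)\to\cA(F)$. Let $\Fl$ be the smallest extension of $F$ which contains all $\ell$-th roots of its elements. Equivalently, it is the maximal pro-$\ell$ extension of $F(\mu_\ell)$.

\begin{Theorem}[Section \ref{ss:general}]\label{thm:main}
For every infinite field $F$ and every prime $\ell\ne\operatorname{char}F$, the map $\rho_F$ induces an isomorphism
\[
\Gal(\Fl/F)\overset{\cong}{\longrightarrow}\cA(F).
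\]
\end{Theorem}

No condition on inertia groups or on non-linear maps is imposed on $\varphi$. We now discuss some consequences and the proof.

\subsubsection*{\textbf{\textup{Topological form.}}}
If $F\subseteq\bbc$, then $\Pi(U)$ is the pro-$\ell$ completion of the classical fundamental groupoid of the manifold $U(\bbc)$ on the base points $U(F)$. Moreover, lines and planes suffice (Proposition \ref{prop:planes}). So a single diagram of discrete groupoids determines the groups $\Gal(\Fl/F)$ for all $\ell$. Taking the product over $\ell$ gives a nilpotent version of Kummer theory, which applies for instance to $F=\bbq(\zeta_\infty)$.

\begin{Corollary}\label{cor:nil}
Let $F\subseteq\bbc$ contain all roots of unity. The Galois group of the maximal pro-nilpotent extension of $F$ is the group of those automorphisms of the pro-nilpotent completions of the groupoids $\pi_1(U(\bbc),U(F))$ which fix the objects and commute with linear morphisms. Here $U$ runs through the arrangement complements of dimension at most two.
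\end{Corollary}

\subsubsection*{\textbf{\textup{Faithfulness.}}}
By Belyi's theorem \cite{Belyi}, $\Gal(\overline\bbq/\bbq)$ acts faithfully on the profinite fundamental group of $\bbp^1\smallsetminus\{0,1,\infty\}$. Belyi's maps are not $\ell$-coverings, so his argument has no direct pro-$\ell$ version. Anderson and Ihara \cite{AI} described the field cut out by the pro-$\ell$ fundamental group of a punctured line in terms of higher circular units. We show that, as the punctures vary, these fields generate everything they possibly can.

\begin{Corollary}\label{cor:belyi}
Let $F$ be as in Theorem \ref{thm:main}, with $\mu_\ell\subset F$. The outer actions of $\Gal(\Fl/F)$ on the geometric pro-$\ell$ fundamental groups of $\bba^1\smallsetminus S$, for finite $S\subset F$, are jointly faithful.
\end{Corollary}

This restricts the possible structure of Galois groups.

\begin{Corollary}\label{cor:unip}
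Let $F$ be a field of characteristic $\neq\ell$ containing $\mu_{\ell^\infty}$. Every finite Galois $\ell$-extension of $F$ lies in the field cut out by a continuous representation of $\Gal(\Fbar/F)$ by unipotent upper triangular matrices over $\bbz_\ell$. In particular, the maximal pro-$\ell$ Galois group of $F$ is an inverse limit of torsion-free nilpotent $\ell$-adic Lie groups.
\end{Corollary}

\subsubsection*{\textbf{\textup{Two uses of Smith theory.}}}
The first task is to find irrational points inside rational linear geometry. If $E=F(\theta)$ with $\theta^\ell\in F$, then multiplication by $\theta$ is an $F$-linear automorphism of order $\ell$ of the projective space of the $F$-vector space $E$, and its fixed scheme is $\Spec E$. On an aspherical space, such fixed points can be recognised in the fundamental groupoid. This lets us extend $\varphi$ from $F$ to $E$, after correcting it by a Galois element, and reduces the theorem to the case $F=\Fl$.

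In that case we must show that $\varphi=1$. The main point is that $\varphi$ commutes, up to conjugation, with the non-linear map $x\mapsto x^\ell$. This map is the restriction of the product $x_1\cdots x_\ell$ to the fixed locus of the cyclic permutation. The product is linear in suitable coordinates, but the permutation is not, and for odd $\ell$ the relevant arrangement complement is not aspherical. We therefore work with its cohomology. After pullback to the solenoid, as in \cite{KS}, a suitable covering has reduced cohomology in a single degree. We show that $\varphi$ commutes with the permutations there, and apply Smith theory to this one module.

Several ingredients have antecedents. The relation between torsion elements, their centralisers and fixed loci goes back to Quillen \cite{Quillen}. It was applied to the Grothendieck--Teichm\"uller group by Lochak and Schneps, with an appendix by Scheiderer \cite{LS}, and to the real section conjecture by P\'al \cite{Pal}. The cohomology just mentioned is an $\ell$-fold multiplicative convolution. Binary convolution was used by Deligne and Terasoma \cite{DT} to study double shuffle relations, and extracting a Frobenius twist from an $\ell$-th tensor power is familiar from Steenrod operations and from Smith theory for sheaves \cite{Treumann}. The last step, an induction along Kummer coverings of genus zero, is modelled on \cite{AI}.

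\subsubsection*{\textbf{\textup{Beyond $\ell$-extensions.}}}
Linear automorphisms of finite order only produce radical extensions. Our method therefore does not describe the full absolute Galois group, and we prove nothing about the Grothendieck--Teichm\"uller conjecture itself.

\begin{Question}
Let $\operatorname{char}F=0$. If the groupoids $\Pi(U)$ are replaced by the full profinite ones, is their automorphism group equal to $\Gal(\Fbar/F)$?
\end{Question}

The paper is organised as follows. Section \ref{sec:prelim} collects facts about arrangement complements, and Section \ref{sec:smith} contains the Smith theory we need. In Section \ref{sec:ascent} we extend automorphisms along radical extensions, and in Section \ref{sec:power} we treat the $\ell$-th power map. Theorem \ref{thm:main} and its corollaries are proved in Section \ref{sec:proof}.

\subsubsection*{\textbf{\textup{Notation.}}}
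Throughout, $F$ is an infinite field of characteristic $\neq\ell$, with separable closure $\Fbar$, and $G_F=\Gal(\Fbar/F)$. We put $k=\mathbb F_\ell$. Fundamental groups, coverings and cohomology of schemes are always formed after base change to $\Fbar$. Cohomology is \'etale cohomology, with coefficients $k$ unless others are shown, and Tate twists are trivialised. A scheme is \emph{acyclic} if it has the cohomology of a point. We write $\bbp(M)$ for the space of lines in $M$. Paths are composed from right to left.

\section{Preliminaries on arrangement complements}\label{sec:prelim}

\subsection{Aspherical schemes}
An \emph{$\ell$-covering} of a connected scheme $X$ is a finite \'etale covering whose monodromy group is an $\ell$-group, and a \emph{pro-$\ell$-covering} is a cofiltered limit of such. We write $\pi(X,x)$, or $\pi(X)$, for the pro-$\ell$ fundamental group and $\hat X$ for the universal pro-$\ell$-covering. Among pro-$\ell$-coverings, $\hat X$ is characterised by being connected with $\Hup^1(\hat X)=0$. All limits of schemes below are limits of affine schemes, so cohomology commutes with them.

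We call $X$ \emph{aspherical} if $\hat X$ is acyclic. A cofiltered limit of aspherical schemes is aspherical. The curve $\bba^1\smallsetminus S$, for finite $S\subset F$, is aspherical, and its group is the free pro-$\ell$ group on suitable inertia generators $t_x$, $x\in S$.

For a morphism $X\to Y$ we write $\Hup^i(Y,X)$ for the relative cohomology. The case $X=\varnothing$ is allowed.

\begin{Lemma}\label{lem:dev}
Let $Y'\to Y$ be a pro-$\ell$-covering and $X'=X\times_YY'$. If $\Hup^i(Y,X)=0$ for some $i$, then $\Hup^i(Y',X')=0$.
\end{Lemma}

\begin{proof}
We may assume that $p\colon Y'\to Y$ is finite. Then $\Hup^i(Y',X')=\Hup^i(Y,X;p_*k)$, and $p_*k$ is an iterated extension of constant sheaves.
\end{proof}

\begin{Lemma}\label{lem:fib}
Let $B$ be a smooth aspherical variety, let $s_1,\dots,s_n$ be regular functions on $B$ whose pairwise differences are invertible, and let $X\subset B\times\bba^1$ be the complement of their graphs. Then $X$ is aspherical, and for every $b\in B(\Fbar)$ the sequence
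\[
1\to\pi(X_b)\to\pi(X)\to\pi(B)\to1
\]
is exact.
\end{Lemma}

\begin{proof}
The higher direct images of $k$ along $X\to B$ commute with base change. The first is constant, with basis the Kummer classes of the functions $t-s_i$, and the later ones vanish. Put $X'=X\times_B\hat B$. As $\hat B$ is acyclic, the inclusion of a fibre $X_b\to X'$ is an isomorphism on cohomology. By Lemma \ref{lem:dev}, so is $X_b\times_{X'}\hat X\to\hat X$. The source has no cohomology in degrees $\geq2$, being a limit of affine curves, and the target is connected with $\Hup^1=0$. Hence both are acyclic. In particular the source is the universal pro-$\ell$-covering of $X_b$, so $\pi(X_b)\cong\pi(X')$.
\end{proof}

\subsection{Neighbourhoods and lines}
The next lemma produces arrangements of fibre type in the sense of \cite{FR}.

\begin{Lemma}\label{lem:basis}
Let $U$ be an arrangement complement and $\Sigma$ a finite set of points of $U_{\Fbar}$. Then $\Sigma$ is contained in an aspherical arrangement complement $V\subseteq U$.
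\end{Lemma}

\begin{proof}
Write $U=\bba^d\smallsetminus\bigcup_iH_i$ with $d>0$. Since $F$ is infinite, there is an $F$-rational direction, parallel to no $H_i$, such that the lines in this direction through the points of $\Sigma$ miss all $H_i\cap H_j$ with $i\ne j$. Project to $\bba^{d-1}$ along it. The $H_i$ become graphs of affine functions $s_i$, and the image of $\Sigma$ lies in the arrangement complement on which all $s_i-s_j$ are invertible. By induction this image has an aspherical neighbourhood $B$ there. Let $V$ be the preimage of $B$ and apply Lemma \ref{lem:fib}.
\end{proof}

\begin{Lemma}\label{lem:lines}
The groupoid $\Pi(U)$ is generated by the images of the groupoids $\Pi(U\cap L)$, where $L$ runs through the $F$-rational lines meeting $U$.
\end{Lemma}

\begin{proof}
Any two points of $U(F)$ lie on such a line. Through $x\in U(F)$ there is an $F$-line $L$ meeting the deleted hyperplanes in distinct points. By Kummer theory $\Hup^1(U)\to\Hup^1(U\cap L)$ is injective, so the map of pro-$\ell$ groups $\pi(U\cap L,x)\to\pi(U,x)$ is surjective.
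\end{proof}

In particular the groups $\pi(U)$ are finitely generated, so $\cA(F)$ is a profinite group and $\rho_F$ is continuous. For $F\subseteq E\subseteq\Fbar$ there is a continuous restriction map $\res\colon\cA(E)\to\cA(F)$, with $\res\circ\rho_E=\rho_F|_{G_E}$. If $E$ is a directed union of subfields $E_i\supseteq F$, then $\cA(E)=\varprojlim\cA(E_i)$.

\subsubsection*{Semi-local spaces}
For a finite non-empty set $\Sigma\subset\bbp(M)(F)$ let $\bbp(M)_\Sigma$ be the limit of all arrangement complements in $\bbp(M)$ containing $\Sigma$. It is aspherical by Lemma \ref{lem:basis}. Let $\Pi(M,\Sigma)$ be its pro-$\ell$ fundamental groupoid on the base points $\Sigma$. This is functorial for linear maps $M\to M'$ which kill no point of $\Sigma$ and send $\Sigma$ into $\Sigma'$.

\begin{Lemma}\label{lem:semilocal}
The group $\cA(F)$ is the group of continuous automorphisms of the functor $(M,\Sigma)\mapsto\Pi(M,\Sigma)$ which fix all objects of the groupoids.
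\end{Lemma}

\begin{proof}
An element of $\cA(F)$ gives such an automorphism by passage to the limit. Conversely, let $\varphi$ be such an automorphism and let $\Sigma\subset U(F)$. The map from $\Pi(M,\Sigma)$ to the full subgroupoid of $\Pi(U)$ on $\Sigma$ is surjective, so it is enough to see that its kernel is stable under $\varphi$. By purity this kernel is topologically generated by the inertia groups of those $F$-hyperplanes $H$ which avoid $\Sigma$ and meet $U$. If $x\in(H\cap U)(F)$, the inertia groups of $H$ die in $\Pi(M,\Sigma\cup\{x\})$. Hence the kernel is topologically generated by the kernels of the maps $\Pi(M,\Sigma)\to\Pi(M,\Sigma\cup\{x\})$ for $x\in U(F)$. Each of these is stable.
\end{proof}

\subsection{The action on cohomology}
An arrangement complement $U$ need not be aspherical. Nevertheless $\cA(F)$ acts on its cohomology, as we now explain.

Let $\cV$ be a discrete $\Pi(U)$-module over $k$, regarded also as a sheaf on $U_{\Fbar}$. For $\varphi\in\cA(F)$, a \emph{$\varphi$-structure} on $\cV$ is a family of automorphisms of the fibres $\cV_x$, $x\in U(F)$, which intertwine the action of each path $p$ with that of $\varphi(p)$.

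Call a set $\cB$ of aspherical arrangement complements open in $U$ \emph{admissible} if, for every point of $U_{\Fbar}$, the members of $\cB$ containing it form a non-empty set which is directed downwards. By Lemma \ref{lem:basis} the set of all of them is admissible.

\begin{Proposition}\label{prop:coh}
For admissible $\cB$ there is a natural isomorphism
\[
\mathrm R\Gamma(U,\cV)\simeq\mathrm R\!\varprojlim_{V\in\cB}\mathrm C^\bullet(\Pi(V),\cV),
\]
where $\mathrm C^\bullet$ denotes continuous cochains. Through the right-hand side, a $\varphi$-structure on $\cV$ defines an automorphism of $\Hup^*(U,\cV)$. It does not depend on $\cB$, and it commutes with restriction to smaller arrangement complements.
\end{Proposition}

\begin{proof}
Write $k_V$ for the extension by zero of the constant sheaf on $V$. The complex with terms $\bigoplus_{V_0\subseteq\dots\subseteq V_n}k_{V_0}$ resolves $k_U$, because its stalks are chain complexes of nerves of directed sets. So $\mathrm R\Gamma(U,\cV)$ is the derived limit of the $\mathrm R\Gamma(V,\cV)$.

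The complex $\mathrm C^\bullet(\Pi(V),\cV)$ is the \v Cech complex for the covering of $V$ by its universal pro-$\ell$-coverings based at the points of $V(F)$. It therefore maps naturally to $\mathrm R\Gamma(V,\cV)$, by a quasi-isomorphism since $V$ is aspherical. The last two assertions follow by comparison with the largest admissible set.
\end{proof}

\section{Fixed points and fundamental groupoids}\label{sec:smith}

\noindent In this section $C=\langle c\rangle$ is a group of order $\ell$. It acts on an affine $\Fbar$-scheme $X=\Spec R$, and we assume that the finitely generated subalgebras of $R$ have bounded dimension. We recall the localisation theorem, cf.\ \cite{Quillen}.

\begin{Proposition}\label{prop:loc}
The restriction $\Hup^n_C(X)\to\Hup^n_C(X^C)$ in equivariant cohomology is an isomorphism for all large $n$.
\end{Proposition}

\begin{proof}
Suppose first that $X$ is of finite type and of dimension $d$. Let $j$ be the inclusion of $X\smallsetminus X^C$ and $q\colon X\to X/C$ the quotient map. The stalks of $q_*j_!k$ are free $k[C]$-modules. So $\Hup^n_C(X,j_!k)=\Hup^n(X/C,(q_*j_!k)^C)$, which vanishes for $n>2d$. In general, write $R$ as a union of $C$-stable finitely generated subalgebras.
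\end{proof}

For a groupoid $\Pi$ with an action of $C$, let $\Pi^{hC}$ be the groupoid of homotopy fixed points. Its objects are the pairs $(x,p)$ with $p\colon x\to cx$ and $c^{\ell-1}(p)\cdots c(p)\,p=1$. A morphism $(x,p)\to(x',p')$ is a morphism $g\colon x\to x'$ with $c(g)p=p'g$. Up to equivalence, $\Pi^{hC}$ is unchanged if a connected groupoid $\Pi$ is replaced by a non-empty $C$-stable full subgroupoid. In the next statement we allow all geometric base points.

\begin{Proposition}\label{prop:smith}
Assume that $X$ is aspherical and that $X^C$ has finitely many connected components. Then the functor
\[
\Pi(X^C)\to\Pi(X)^{hC},\qquad x\mapsto(x,1),
\]
is an equivalence.
\end{Proposition}

\begin{proof}
An object $\xi$ of $\Pi(X)^{hC}$ determines a lift of the action of $C$ to $\hat X$, and its automorphism group is the centraliser $Z\subseteq\pi(X)$ of this lift. The fibre of $\hat X^C\to X^C$ over $x$ is the set of morphisms $\xi\to(x,1)$. The fixed locus of an automorphism of a finite \'etale covering is open and closed. Hence, over each component of $X^C$, the scheme $\hat X^C$ is either empty or a $Z$-torsor.

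As $\hat X$ is acyclic, Proposition \ref{prop:loc} shows that
\[
\Hup^n_C(\hat X^C)=\bigoplus_{i\le n}\Hup^i(\hat X^C)
\]
is one-dimensional for large $n$. So $\hat X^C$ is acyclic. It is therefore non-empty, it lies over a single component of $X^C$, and it is the universal pro-$\ell$-covering of that component. The first statement is essential surjectivity, and the other two give full faithfulness.
\end{proof}

\begin{Corollary}\label{cor:inner}
Assume $\mu_\ell\subset F$. If $\varphi\in\cA(F)$ acts by an inner automorphism on $\pi(U)$ for every one-dimensional $U$, then $\varphi=1$.
\end{Corollary}

\begin{proof}
If $U\subset\bbp^1$ has at least three punctures, then $\pi(U)$ has trivial centre. So there are unique elements $g_a\in\pi(U,a)$ such that $\varphi(p)=g_b\,p\,g_a^{-1}$ for all paths $p\colon a\to b$. By uniqueness they are compatible with shrinking $U$ and with M\"obius transformations. Thus $g_a$ defines an element of $\pi(\bbp^1_{\{a\}},a)$ which is invariant under the stabiliser of $a$ in $\mathrm{PGL}_2(F)$.

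Take $a=0$ and let $C=\mu_\ell$ act by scaling. The only fixed point in $\bbp^1_{\{0\}}$ is $0$, so $\pi(\bbp^1_{\{0\}},0)^C=1$ by Proposition \ref{prop:smith}. Hence all $g_a$ are trivial, and $\varphi=1$ by Lemma \ref{lem:lines}.
\end{proof}

\section{Ascent along radical extensions}\label{sec:ascent}

\begin{Theorem}\label{thm:ascent}
Let $E=F(\theta)\subset\Fbar$, where $\theta^\ell\in F$.
\begin{enumerate}
\item[(i)] Every element of $\cA(F)$ has the form $\rho_F(\gamma)\res(\psi)$ with $\gamma\in G_F$ and $\psi\in\cA(E)$.
\item[(ii)] If $\gamma\in G_F$ and $\rho_F(\gamma)=1$, then $\gamma\in G_E$ and $\rho_E(\gamma)=1$.
\end{enumerate}
\end{Theorem}

The case $E=F(\mu_\ell)$ is included. We may assume $\theta\notin F$, so that $\theta$ generates a subgroup $C$ of order $\ell$ in $E^\times/F^\times$. Let $\iota\colon E\to\Fbar$ be the inclusion.

Let $M$ be an $E$-vector space, with underlying $F$-vector space $M_F$. For a finite non-empty set $\Sigma$ of non-zero vectors of $M$ put
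\[
\Sigma^\sharp=\{[\theta^iv]\mid v\in\Sigma,\ 0\le i<\ell\}\subset\bbp(M_F)(F).
\]
The group $C$ acts $F$-linearly on $\bbp(M_F)_{\Sigma^\sharp}$. We also have the $E$-scheme $\bbp(M)_\Sigma$, and we denote its groupoid by $\Pi_E(M,\Sigma)$.

\begin{Lemma}\label{lem:fixed}
The geometric components of the fixed locus of $C$ in $\bbp(M_F)_{\Sigma^\sharp}$ are indexed by $\Hom_F(E,\Fbar)$. The component indexed by $\sigma$ is $\bbp(M)_\Sigma\otimes_{E,\sigma}\Fbar$.
\end{Lemma}

\begin{proof}
The eigenspaces of $\theta$ in $M\otimes_F\Fbar$ are the spaces $M\otimes_{E,\sigma}\Fbar$. Every $F$-linear form on $M$ is $\Tr_{E/F}\circ\mu$ for a unique $E$-linear form $\mu$, and its restriction to an eigenspace is the base change of $\mu$. If the $F$-linear form vanishes nowhere on $\Sigma^\sharp$, then $\mu$ vanishes nowhere on $\Sigma$. Conversely, if $\mu$ vanishes nowhere on $\Sigma$, then $\Tr_{E/F}\circ(e\mu)$ vanishes nowhere on $\Sigma^\sharp$ for general $e\in E$. So the deleted hyperplanes match.
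\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ascent}]
Let $\varphi\in\cA(F)$. As $C$ acts linearly, $\varphi$ acts on the groupoids
\[
\Theta(M,\Sigma)=\Pi(M_F,\Sigma^\sharp)^{hC},
\]
compatibly with $E$-linear maps. By Proposition \ref{prop:smith} and Lemma \ref{lem:fixed}, the groupoid $\Theta(E,\{1\})$ is equivalent to the discrete set $\Hom_F(E,\Fbar)$. Thus $\cA(F)$ acts on this set, and $G_F$ acts through $\rho_F$ in the usual transitive way. After multiplying $\varphi$ by an element of $\rho_F(G_F)$, we may assume that it fixes $\iota$. We shall construct $\psi\in\cA(E)$ with $\res(\psi)=\varphi$.

Choose an object $\xi$ of $\Theta(E,\{1\})$ in the class $\iota$. There is a unique morphism $h$ from $\xi$ to the fixed point indexed by $\iota$, and a unique morphism $g\colon\xi\to\varphi(\xi)$. Regard each $v\in\Sigma$ as an $E$-linear map $E\to M$. Proposition \ref{prop:smith} and Lemma \ref{lem:fixed} give, by means of $v_*h$ and $w_*h$, an identification
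\[
\Hom_{\Pi_E(M,\Sigma)}([v],[w])=\Hom_{\Theta(M,\Sigma)}(v_*\xi,w_*\xi).
\]
For $\alpha$ in this set define
\[
\psi(\alpha)=(w_*g)^{-1}\,\varphi(\alpha)\,(v_*g).
\]
This is a continuous bijection, compatible with composition and with $E$-linear maps. If $w=ev$ with $e\in E^\times$, the identity path from $[v]$ to $[w]$ is the image of the unique path from $[1]$ to $[e]$ in $\Pi_E(E,\{1,e\})$, so it is fixed by $\psi$. Hence $\psi$ does not depend on the vectors chosen to represent the base points. By Lemma \ref{lem:semilocal} it is an element of $\cA(E)$.

To compute $\res(\psi)$, let $M=M_0\otimes_FE$ and $\Sigma\subset M_0$. Choose an $F$-linear form $\lambda$ on $E$ with $\lambda(\theta^i)\ne0$ for all $i$, and put $r=1\otimes\lambda\colon M_F\to M_0$. This induces a morphism $\bbp(M_F)_{\Sigma^\sharp}\to\bbp(M_0)_\Sigma$. On the fixed component indexed by $\iota$ it is the canonical map coming from extension of scalars. For $v\in\Sigma$ the map $r\circ v$ has rank one, so it sends $g$ and $h$ to identity paths. Therefore $r_*\psi(\alpha)=\varphi(r_*\alpha)$, which says that $\res(\psi)=\varphi$. This proves (i).

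If $\varphi=\rho_F(\gamma)$ with $\gamma\in G_E$, then $g=\gamma(h)^{-1}h$ by uniqueness, and the formula for $\psi$ gives $\psi=\rho_E(\gamma)$. If $\rho_F(\gamma)=1$, then $\gamma$ fixes $\iota$, and the construction gives $\psi=1$. This proves (ii).
\end{proof}

\section{The $\ell$-th power map}\label{sec:power}

\noindent Throughout this section we assume $F=\Fl$ and fix $\varphi\in\cA(F)$.

\subsection{The solenoid}
Let $\bbt=\varprojlim\Gm$, the limit being taken along the $\ell$-th power maps. This is the universal pro-$\ell$-covering of $\Gm$. It is an acyclic group scheme on which $x\mapsto x^\ell$ is an automorphism.

\begin{Lemma}\label{lem:gm}
The automorphism $\varphi$ is the identity on $\Pi(\Gm)$.
\end{Lemma}

\begin{proof}
The paths starting at $1$ form the group of points of $\bbt$ above $F^\times$. This is an $\ell$-divisible extension of $F^\times$ by $\bbz_\ell(1)$. As $\varphi$ commutes with translations, it is an automorphism of this group. So $p\mapsto\varphi(p)/p$ is a homomorphism from an $\ell$-divisible group to $\bbz_\ell(1)$, and hence trivial.
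\end{proof}

For finite $S\subset F^\times$ put $U_S=\Gm\smallsetminus S$, and let $\tilde S$ and $\tilde U_S$ be the preimages of $S$ and $U_S$ in $\bbt$. We write
\[
\pi_S=\pi(U_S),\qquad N_S=\pi(\tilde U_S)=\ker(\pi_S\to\bbz_\ell(1)).
\]
These are free pro-$\ell$ groups on which $\varphi$ acts, and $\hat U_S\to\tilde U_S$ is an $N_S$-torsor. The aim of the section is the following result.

\begin{Theorem}\label{thm:power}
Let $T_0\subset F^\times$ be finite, let $S_0$ be the set of all $\ell$-th roots of its elements, and let $j\colon\pi_{S_0}\to\pi_{T_0}$ be induced by $x\mapsto x^\ell$. Then $\varphi\circ j$ and $j\circ\varphi$ agree on $N_{S_0}$, up to conjugation by an element of $\pi_{T_0}$.
\end{Theorem}

\subsection{A hypersurface in a product of universal coverings}
Let $n\ge1$, and let $S,T\subset F^\times$ be finite sets such that $T$ contains every product of $n$ elements of $S$, repetitions allowed. Define
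\[
Y_n(S,T)=\{(x_1,\dots,x_n;z)\in\hat U_S^n\times\hat U_T\mid x_1\cdots x_n=z\text{ in }\bbt\}.
\]
The group $N_S^n\times N_T$ acts on this scheme.

\begin{Lemma}\label{lem:Y}
Put $Y=Y_n(S,T)$.
\begin{enumerate}
\item[(i)] The reduced cohomology of $Y$ vanishes outside degree $n-1$.
\item[(ii)] If $1\ne g\in N_S^n$, then $g-1$ is surjective on $\Hup^{n-1}(Y)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The quotient $Z=Y/N_S^n$ is open in
\[
\{(x;z)\in\bbt^n\times\hat U_T\mid x_1\cdots x_n=z\}\cong\bbt^{n-1}\times\hat U_T.
\]
Its complement is the union of the divisors $\{x_i\in\tilde S\}$, which is the pullback of a normal crossings divisor along a pro-\'etale map. For $J\subsetneq\{1,\dots,n\}$ the intersection of the divisors with $i\in J$ is $\tilde S^J\times\bbt^{n-1-|J|}\times\hat U_T$, and the last two factors are acyclic. The intersection of all $n$ divisors is empty by the assumption on $T$. By purity and the Leray spectral sequence,
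\[
\Hup^q(Z)=\bigoplus_{|J|=q}\Hup^0(\tilde S^J)\quad\text{for }q<n,\qquad\Hup^q(Z)=0\quad\text{for }q\ge n.
\]
The same calculation for $\tilde U_S^n\subset\bbt^n$ gives the first formula for all $q$, compatibly with the map $Z\to\tilde U_S^n$. So the relative cohomology of this map is concentrated in degree $n$. By Lemma \ref{lem:dev} the same holds for $Y\to\hat U_S^n$. As $\hat U_S^n$ is acyclic, (i) follows.

For (ii), let $\Gamma\cong\bbz_\ell$ be the closed subgroup generated by $g$. The cokernel of $g-1$ is $\Hup^1(\Gamma,\Hup^{n-1}(Y))$, which embeds in $\Hup^n(Y/\Gamma)$. This group vanishes by Lemma \ref{lem:dev}, because $\Hup^n(Z)=0$.
\end{proof}

We now make our choices. Let $S\supseteq S_0$ be a finite set such that
\begin{equation}\label{eq:asym}
S\neq cS^{-1}\quad\text{for all }c\in F^\times .
\end{equation}
Such a set is obtained by adjoining one general element to any finite set with at least two elements. Let $T$ be the set of products of $\ell$ elements of $S$; it contains $T_0$. Theorem \ref{thm:power} is unaffected by scaling and by a change of base point. So we may assume $1\notin T$, hence $1\notin S$, and take $1$ as base point everywhere. Put $Y=Y_\ell(S,T)$ and
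\[
W=\{(x_1,\dots,x_\ell)\in U_S^\ell\mid x_1\cdots x_\ell\in U_T\}.
\]
In the coordinates $y_i=x_1\cdots x_i$, with $y_0=1$, the variety $W$ is the complement of the hyperplanes
\[
y_i=0,\qquad y_i=sy_{i-1}\quad(s\in S),\qquad y_\ell=t\quad(t\in T).
\]
We regard it as an arrangement complement in this way. The maps $x_i=y_i/y_{i-1}\colon W\to U_S$ and $y_\ell\colon W\to U_T$ are linear.

The map $Y\to W$ is a pro-$\ell$-covering. Its fibre over $w\in W(F)$ consists of tuples of paths, from $1$ to $x_i(w)$ in $U_S$ and from $1$ to $y_\ell(w)$ in $U_T$, subject to one equation in $\Pi(\Gm)$. By Lemma \ref{lem:gm}, applying $\varphi$ to all the paths preserves the fibre. By the linearity of the $x_i$ and of $y_\ell$, this is a $\varphi$-structure on the direct image of $k$. Proposition \ref{prop:coh} now gives an automorphism $\Phi$ of
\[
H=\Hup^{\ell-1}(Y),
\]
and by construction
\begin{equation}\label{eq:semilin}
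\Phi\circ g=\varphi(g)\circ\Phi\qquad\text{for }g\in N_S^\ell\times N_T.
\end{equation}

\subsection{Permutations}
The symmetric group acts on $W$ and $Y$ by permuting the $x_i$. Its action on $W$ is not linear.

\begin{Proposition}\label{prop:sym}
The automorphism $\Phi$ commutes with the action of the symmetric group on $H$.
\end{Proposition}

\begin{proof}
It suffices to treat the transposition $\tau$ of $x_i$ and $x_{i+1}$. It fixes $y_m$ for $m\ne i$ and sends $y_i$ to $y_{i-1}y_{i+1}/y_i$. Let $W^\circ\subseteq W$ be the arrangement complement on which $x_ix_{i+1}\notin S\cdot S$, and let $Y^\circ$ be its preimage in $Y$.

\smallskip\noindent\emph{Step 1: $\tau$ commutes with $\varphi$ on $\Hup^*(Y^\circ)$.}
Forgetting $y_i$ maps $W^\circ$ onto an arrangement complement $W'$. The fibres are affine lines minus the points $0$, $sy_{i-1}$ and $y_{i+1}/s$ for $s\in S$, and these are distinct by the definition of $W^\circ$. For an aspherical arrangement complement $V\subseteq W'$ let $V^+$ be its preimage. By Lemmas \ref{lem:fib} and \ref{lem:basis} the $V^+$ form an admissible set, and each is stable under $\tau$. Clearly $\tau$ commutes with $\varphi$ on the fibres of $Y\to W$. By Proposition \ref{prop:coh} it remains to show that $\tau$ commutes with $\varphi$ on $\Pi(V^+)$.

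The paths on which they commute form a subgroupoid. It contains the image of $\Pi(Z)$ whenever $e\colon Z\to V^+$ and $\tau\circ e$ are both linear. This applies to the fibres over $F$-points of $V$, on which $\tau$ is a M\"obius transformation. It also applies to the hyperplane sections $Z_a=\{y_i=ay_{i-1}\}$, for $a\in F^\times\smallsetminus S$, on which $\tau$ replaces $y_i$ by $y_{i+1}/a$.

Each $Z_a$ projects isomorphically onto a dense open subset of $V$, so $\pi(Z_a)\to\pi(V)$ is surjective. Every $F$-point of $V^+$ lies on a fibre and on some $Z_a$. By the exact sequence of Lemma \ref{lem:fib}, the subgroupoid contains all loops. It is also connected, as any two of the $Z_a$ meet a common $F$-rational fibre. So it is all of $\Pi(V^+)$.

\smallskip\noindent\emph{Step 2: the kernel of $H\to\Hup^{\ell-1}(Y^\circ)$ is killed by an element $\vartheta$ of the group ring of $N_S^\ell$ which is surjective on $H$.}
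If $\ell=2$, then $Y^\circ=Y$ and we take $\vartheta=1$. Let $\ell$ be odd. By the Gysin sequence, the kernel is a quotient of $\bigoplus_{c\in S\cdot S}\Hup^{\ell-3}(D_c)$, where $D_c\subset Y$ is the preimage of the hyperplane $x_ix_{i+1}=c$. The scheme $D_c$ maps to the profinite set of points $\tilde c\in\bbt$ above $c$. Its fibres are products $\Delta\times Y'$ with
\[
\Delta=\{(x,x')\in\hat U_S^2\mid xx'=\tilde c\},\qquad Y'\cong Y_{\ell-2}(S,c^{-1}T).
\]
Here $\Delta$ is a limit of affine curves, and $\Hup^{\ell-4}(Y')=0$ by Lemma \ref{lem:Y}(i), since $\ell\neq4$. The K\"unneth formula gives
\[
\Hup^{\ell-3}(\Delta\times Y')=\Hup^0(\Delta)\otimes\Hup^{\ell-3}(Y').
\]

By \eqref{eq:asym} there is $s\in S$ with $c/s\notin S$. Let $R\subset N_S$ be the closed subgroup generated by all inertia groups above $s$. It is normal and non-trivial. The scheme $\Delta$ is an $N_S\times N_S$-torsor over $\tilde U_{S\cup cS^{-1}}$, and its second factor is unramified above $s$. So the monodromy group of this torsor contains the normal subgroup $R\times1$, which therefore acts trivially on $\Hup^0(\Delta)$.

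Choose $1\ne g_c\in R$ and place it in the $i$-th factor of $N_S^\ell$. It acts trivially on $\Hup^{\ell-3}$ of each fibre of $D_c$, and hence on $\Hup^{\ell-3}(D_c)$. Each $D_c$ is stable under $N_S^\ell$, so $\vartheta=\prod_c(g_c-1)$, in any order, kills the direct sum. It is surjective on $H$ by Lemma \ref{lem:Y}(ii).

\smallskip\noindent\emph{Step 3.}
Let $\beta=\Phi^{-1}\tau^{-1}\Phi\tau$. By \eqref{eq:semilin} it commutes with $N_S^\ell$. By Step 1, $(\beta-1)H$ lies in the kernel of restriction to $Y^\circ$. Hence
\[
(\beta-1)H=(\beta-1)\vartheta H=\vartheta(\beta-1)H=0.\qedhere
\]
\end{proof}

\subsection{Passing to the diagonal}
We need an algebraic lemma. The fixed point argument at its end is due to Coleman \cite{Coleman}.

\begin{Lemma}\label{lem:bimod}
Let $N\neq1$ be a free pro-$\ell$ group, $I$ the augmentation ideal of $A=k[[N]]$, and $\alpha$ an automorphism of $N$. Suppose that there is an additive bijection $\psi\colon I\to I$ with $\psi(axb)=a\,\psi(x)\,\alpha(b)$ for all $a,b\in A$ and $x\in I$. Then $\alpha$ is inner.
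\end{Lemma}

\begin{proof}
The ring $A$ is a ring of non-commutative power series in variables $X_1,\dots$. In particular it has no zero divisors, and every element of $I$ is uniquely of the form $\sum_jX_ja_j$. For $x,y\in I$ we have
\[
x\,\psi(y)=\psi(xy)=\psi(x)\,\alpha(y).
\]
Take $x=X_1$ and compare the coefficients of $X_1$. This gives $u\in A$ with $\psi(y)=u\,\alpha(y)$ for all $y\in I$. Substituting back and cancelling, we get $xu=u\,\alpha(x)$ for all $x\in I$, so $g\,u\,\alpha(g)^{-1}=u$ for all $g\in N$. Since $\psi$ is surjective, $u\notin I$.

Thus $u$ is a $k$-valued measure on $N$, of non-zero total mass, which is invariant under the action $n\mapsto g\,n\,\alpha(g)^{-1}$ of $N$. On each finite quotient of $N$ the orbits have $\ell$-power size, so one of them is a point. By compactness there is a fixed point in $N$, and $\alpha$ is inner.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:power}]
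The map $z\mapsto z^{1/\ell}$ is an open immersion $\tilde U_T\to\tilde U_S$. It induces a surjection $\kappa\colon N_T\to N_S$. Let $C$ be the group of cyclic permutations of the $x_i$. Then
\[
Y^C=\{(x,z)\in\hat U_S\times\hat U_T\mid x^\ell=z\text{ in }\bbt\}
\]
is an $N_S$-torsor over $\hat U_T$, so $Y^C\cong N_S\times\hat U_T$. The group $N_S\times N_T$, with $N_S$ embedded diagonally, commutes with $C$. It acts on the set $N_S$ of components of $Y^C$ by $n\mapsto g\,n\,\kappa(h)^{-1}$.

The reduced cohomology of $Y$ is $H$, in degree $\ell-1$. That of $Y^C$ is $\Hup^0(Y^C)/k$, in degree $0$. For large $n$, Proposition \ref{prop:loc} therefore gives an isomorphism of $N_S\times N_T$-modules
\[
\Hup^{n-\ell+1}(C,H)\cong\Hup^0(Y^C)/k.
\]
By Proposition \ref{prop:sym}, $\Phi$ acts on the left-hand side. The dual of the right-hand side is the augmentation ideal $I$ of $k[[N_S]]$. By \eqref{eq:semilin} we obtain a continuous linear bijection $\psi\colon I\to I$ with
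\[
\psi(g\,x\,\kappa(h))=\varphi(g)\,\psi(x)\,\kappa(\varphi(h))\qquad(g\in N_S,\ h\in N_T).
\]
As $N_S$ acts faithfully on $I$ from the right, $\varphi(\ker\kappa)=\ker\kappa$. So there is an automorphism $\varphi'$ of $N_S$ with $\varphi'\circ\kappa=\kappa\circ\varphi$. Lemma \ref{lem:bimod}, applied to $\varphi^{-1}\circ\psi$, shows that $\varphi^{-1}\varphi'$ is inner. That is, $\kappa$ commutes with $\varphi$ up to conjugation.

Finally, $j$ restricts to an isomorphism $N_{S_0}\to N_{T_0}$. Its inverse is induced by $\kappa$ through the surjections $N_T\to N_{T_0}$ and $N_S\to N_{S_0}$, and these commute with $\varphi$.
\end{proof}

\section{Galois groups as automorphism groups}\label{sec:proof}

\subsection{Fields closed under $\ell$-th roots}

\begin{Theorem}\label{thm:closed}
If $F=\Fl$, then $\cA(F)=1$.
\end{Theorem}

\begin{proof}
Let $\varphi\in\cA(F)$. For $U=\bba^1\smallsetminus S$ let $\pi=\pi(U)$, free on inertia generators $t_x$, and let $I\subset k[[\pi]]$ be the augmentation ideal. The graded ring $\bigoplus_nI^n/I^{n+1}$ is the free associative algebra on the classes $e_x$ of the $t_x-1$. The classes of the elements $g-1\in I^n$ with $g\in\pi$ form the degree $n$ part $\mathfrak l_n$ of the free restricted Lie algebra on the $e_x$, see \cite{Lazard}. Both algebras are graded by multidegrees in $\bbz_{\geq0}^S$.

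Say that $\varphi$ is \emph{$n$-trivial} on $U$ if, after composition with an inner automorphism of $\pi$, it is the identity modulo $I^{n+1}$. Applying Lemma \ref{lem:gm} to the linear maps $t-x\colon U\to\Gm$, we see that $\varphi$ is trivial on $\pi^{\mathrm{ab}}$. So it is $1$-trivial on every $U$. We shall show that $n$-triviality on all $U$ implies $(n+1)$-triviality on all $U$. By compactness $\varphi$ is then inner on all $U$, and Corollary \ref{cor:inner} finishes the proof.

We may enlarge $S$ and assume $|S|\ge4$. Compose $\varphi$ with an inner automorphism of $\pi$ so that it is the identity modulo $I^{n+1}$. Let $D(e_x)$ be the class of $\varphi(t_x)-t_x$ in $I^{n+1}/I^{n+2}$. We must find $f\in\mathfrak l_n$ with $D(e_x)+[f,e_x]=0$ for all $x$.

Fix $c\in S$ and translate it to $0$. Let $U'\to U$ be the covering $t\mapsto t^\ell$. As $F=\Fl$, the curve $U'$ is again an arrangement complement. Its group $\pi'\subset\pi$ is generated by $t_c^\ell$ and the conjugates of the $t_x$ with $x\ne c$. So if $\mathfrak a$ is the augmentation ideal of $\pi'$, the image of $\mathfrak a^{n+1}$ in $I^{n+1}/I^{n+2}$ is spanned by words not containing $e_c$. By Theorem \ref{thm:power} and $n$-triviality on $U'$, there is $g\in\pi$ with
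\[
g\,\varphi(t_x)\,g^{-1}-t_x\in\mathfrak a^{n+1}\qquad\text{for all }x\ne c.
\]
In a free associative algebra, a homogeneous element of positive degree which commutes with two distinct generators is zero. Hence $g-1\in I^n$. If $f_c\in\mathfrak l_n$ is its class, we conclude:
\begin{equation}\label{eq:noc}
\text{for $x\neq c$, no word of $D(e_x)+[f_c,e_x]$ contains $e_c$.}
\end{equation}

Every word of $D(e_x)$ contains $e_x$, because $\varphi$ is compatible with filling in the puncture $x$. So we can write $D=\sum_\nu D_\nu$, where $D_\nu$ raises multidegrees by $\nu\in\bbz_{\ge0}^S$ and $|\nu|=n$. Let $f_{c,\nu}$ be the component of $f_c$ of multidegree $\nu$. If $c$ lies in the support of $\nu$, then \eqref{eq:noc} gives
\begin{equation}\label{eq:nu}
D_\nu(e_x)+[f_{c,\nu},e_x]=0
\end{equation}
for all $x\neq c$.

Equation \eqref{eq:nu} also holds for $x=c$. Indeed, suppose that the support of $\nu$ contains a second point $c'$. Then $f_{c,\nu}-f_{c',\nu}$ commutes with at least two generators, so it is zero, and we may use \eqref{eq:nu} for $c'$. If instead the support is $\{c\}$, then $[f_{c,\nu},e_c]=0$, and $D_\nu(e_c)$ is a multiple of $e_c^{n+1}$. This multiple is zero because $\varphi$ is trivial on $\pi^{\mathrm{ab}}$. Choosing one $c$ for each $\nu$, we can take $f=\sum_\nu f_{c,\nu}$.
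\end{proof}

\subsection{General fields}\label{ss:general}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The field $\Fl$ is the directed union of the fields $E$ obtained from $F$ by finitely many successive adjunctions of $\ell$-th roots.

Let $\varphi\in\cA(F)$. By repeated use of Theorem \ref{thm:ascent}(i), the compact set
\[
\{(\gamma,\psi)\in G_F\times\cA(E)\mid\varphi=\rho_F(\gamma)\res(\psi)\}
\]
is non-empty for each such $E$. So the inverse limit of these sets is non-empty. Since $\varprojlim\cA(E)=\cA(\Fl)=1$ by Theorem \ref{thm:closed}, it follows that $\varphi=\rho_F(\gamma)$ for some $\gamma$.

If $\rho_F(\gamma)=1$, then $\gamma$ fixes every $E$ by repeated use of Theorem \ref{thm:ascent}(ii). Conversely, if $\gamma$ fixes $\Fl$, then $\rho_F(\gamma)\in\res\cA(\Fl)=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:belyi}]
Combine Corollary \ref{cor:inner} with the injectivity in Theorem \ref{thm:main}.
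\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:unip}]
The field $F$ is infinite. Let $\pi=\pi(\bba^1\smallsetminus S,a)$ with $a\in F\smallsetminus S$, and let $J$ be the augmentation ideal of $\bbz_\ell[[\pi]]$. The group $G_F$ acts trivially on $\pi^{\mathrm{ab}}=\bbz_\ell(1)^S$, hence on the free $\bbz_\ell$-modules $J^m/J^{m+1}$. So it acts on $\bbz_\ell[[\pi]]/J^n$ by unipotent upper triangular matrices. By Corollary \ref{cor:belyi} the kernels of these representations intersect in $G_{\Fl}$. By compactness, an open subgroup containing $G_{\Fl}$ contains the kernel of a finite direct sum of them.
\end{proof}

\subsection{Lines and planes}

\begin{Proposition}\label{prop:planes}
Let $F\subseteq\bbc$. The group $\cA(F)$ does not change if only arrangement complements of dimension at most two are used in its definition.
\end{Proposition}

\begin{proof}
Let $\varphi$ be given in dimension at most two. By Lemma \ref{lem:lines} it has at most one extension. Let $\dim U\ge3$. Call an $F$-line or $F$-plane \emph{general} if it is transversal to all intersections of the deleted hyperplanes. By the theorem of Zariski and Lefschetz \cite{HL}, a general line induces a surjection onto $\pi(U)$ and a general plane induces an isomorphism.

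Suppose that $x,z\in U(F)$ span a general line. A general plane containing this line gives an automorphism of the full subgroupoid of $\Pi(U)$ on $\{x,z\}$. It does not depend on the plane, since it is determined by the line. These automorphisms are compatible on every triangle with general sides which spans a general plane. By comparing with a third, sufficiently general point, we see that the automorphism of $\pi(U,z)$ does not depend on $x$.

For an arbitrary path $p\colon x\to y$, choose $z$ such that the lines $xz$ and $yz$ are general. Write $p=q'^{-1}q$ with $q\colon x\to z$ and $q'\colon y\to z$, and put $\varphi_U(p)=\varphi(q')^{-1}\varphi(q)$. This is unchanged when $z$ is replaced by a sufficiently general point $w$, by compatibility on the triangles $xzw$ and $yzw$. So it is independent of all choices and defines an automorphism of $\Pi(U)$.

Now let $L$ be any $F$-line, let $x,y\in(U\cap L)(F)$, and choose $z\notin L$ as above. Let $P$ be the plane spanned by $L$ and $z$. The lines $xz$ and $yz$ are general in $P$ too, so every path from $x$ to $y$ in $U\cap P$ is a composite of paths in these two lines. Hence $\varphi_U$ is compatible with $\varphi_{U\cap P}$ on such paths, and therefore with $\varphi_{U\cap L}$. A linear morphism sends each line to a line or a point, so by Lemma \ref{lem:lines} the $\varphi_U$ commute with all linear morphisms.
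\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:nil}]
A pro-nilpotent completion is the product of the pro-$\ell$ completions, and every continuous automorphism respects this decomposition. By Riemann's existence theorem and Proposition \ref{prop:planes}, the group in question is $\prod_\ell\cA(F)$. By Theorem \ref{thm:main} this is $\prod_\ell\Gal(\Fl/F)$, the maximal pro-nilpotent quotient of $G_F$.
\end{proof}

\end{document}
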